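# A complete dichotomy for counting subgraphs modulo any integer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the parameterized complexity of counting subgraphs modulo q, for every q ≥ 2 and every recursively enumerable class of patterns. This proves a conjecture of Curticapean, Dell and Husfeldt. The proof develops the fracture method of Roth, Schmitt and Wellnitz into a reduction from counting cliques that uses no division.

## 1. Introduction

Let sub(H,G) be the number of subgraphs of G isomorphic to H, and let cl_k(G) = sub(K_k,G). For a class 𝓗, the problem #Sub(𝓗) mod q asks for sub(H,G) mod q, given H ∈ 𝓗 and G. The parameter is |V(H)|. We call a problem *Mod_qW[1]-complete* if it is equivalent, under parameterized Turing reductions, to computing cl_k(G) mod q. For q = 2 one writes ⊕W[1].

Let vc(H) be the vertex-cover number. The *matching-split number* ms(H) is the least number of vertices whose deletion leaves maximum degree at most 1.

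### Previous results

Curticapean and Marx [1] proved that exact counting takes polynomial time if vc is bounded on 𝓗, and is #W[1]-hard otherwise.

Curticapean, Dell and Husfeldt [2] showed that counting modulo 2^a takes polynomial time if ms is bounded. They proved hardness for classes of unbounded treewidth and for paths modulo 2. Modulo odd primes, they proved hardness for matchings, and hence for hereditary classes of unbounded vc. They conjectured that all remaining cases are hard: unbounded ms modulo 2, and unbounded vc modulo odd primes.

The strongest later result I know of is due to Goldberg and Roth [3], who proved the conjecture modulo 2 for hereditary classes and for classes of trees.

### New results

**Theorem 1.** Let 𝓗 be a recursively enumerable class of graphs, and let q = 2^a·q′ ≥ 2 with q′ odd.

1. If vc is bounded on 𝓗, then #Sub(𝓗) mod q is solvable in polynomial time.
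2. If vc is unbounded and ms is bounded, it is solvable in polynomial time when q′ = 1, and is Mod_{q′}W[1]-complete when q′ > 1.
3. If ms is unbounded, it is Mod_qW[1]-complete.

The algorithms are those of [1,2]. The hardness statements are new, and they prove both parts of the conjecture. They follow from an identity over the integers.

**Theorem 2.** For every k ≥ 2 there is M such that the following holds for every graph H.

(a) If ms(H) > M, then from any graph G one can compute, in time f(H,k)·|G|^{O(1)} with f computable, integers a_i and graphs G_i with

  cl_k(G) = Σ_i a_i · sub(H,G_i).

(b) If vc(H) > M, the same holds with 2^e·cl_k(G) on the left, for some e computable from H and k.

We do not obtain fine-grained lower bounds on the exponent of the running time, which [3] does for hereditary classes.

### Method

Roth, Schmitt and Wellnitz [4] express the coefficient of a graph Q in a coloured homomorphism expansion as an integer sum over the *fractures* of Q, that is, the ways of splitting its vertices. They isolate this term by tensor products, following [5], and cancel most fractures by a group action. Fractures were applied to modular counting in [3,6].

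An arbitrary pattern has no symmetry to exploit. We instead add up the coefficients of a family of quotients of H, chosen so that all fractures but one cancel. Sections 3 and 4 construct such families. Section 5 shows that one of them exists whenever ms(H) is large.

## 2. Blueprints and their coefficients

All graphs are finite and simple. Fix k ≥ 2 and H. Let Γ be the k×k grid, let m = |E(Γ)|, and put μ(j) = (−1)^{j−1}(j−1)!.

A graph *over* Q is a graph with a homomorphism to Q. The preimage of a vertex is its *fibre*, and the image of an edge is its *colour*. Homomorphisms, embeddings and isomorphisms between graphs over Q must commute with the maps to Q.

A **blueprint** is a graph Q with the following data:

- a set S of *free* vertices, the others being *fixed*;
- a set of *optional* edges, each with a fixed end;
- a matching of *tied* edges in Q[S].

We require that Q[S], with its tied edges contracted, has Γ as a minor. A *cell* is a tied edge, or a free vertex on no tied edge. No edge is optional or tied unless we say so.

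A **lift** is a graph F over Q, taken up to isomorphism over Q, such that:

- F ≅ H as an abstract graph;
- every vertex and every non-optional edge of Q has a preimage;
- every fixed vertex has exactly one preimage;
- the preimages of each tied edge form a matching.

The blueprint is **tame** if every lift has two further properties. First, the preimages of each tied edge match its two fibres perfectly. Second, each vertex in a fibre of size at least 2 has a *private edge*: an incident edge that is the only preimage of a non-optional edge.

For a tame blueprint and a cell z, let j_z(F) be the size of a fibre over z. Define

  w(F) = ∏_z μ(j_z(F)),  γ(Q) = Σ_{lifts F} w(F).

This extends the coefficient formula of [4].

**Lemma 3.** If Q is tame, then γ(Q)·cl_k(G) is an integer combination of values sub(H,G_i), computable in time f(H,Q)·|G|^{O(1)}.

*Proof.* Call a graph over Q a *host* if:

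- its fixed fibres are singletons;
- it is complete bipartite over each optional edge;
- it is a perfect matching over each tied edge.

Hosts are closed under the tensor product over Q, and hom(F, G′×A) = hom(F,G′)·hom(F,A).

For a host G′, let g(G′) count the copies of H in G′ that meet every fibre and every non-optional colour. By inclusion–exclusion, g(G′) is an integer combination of values of sub(H,·) on subgraphs of G′. Each counted copy is a lift. Private edges rule out nontrivial automorphisms of lifts, so g(G′) = Σ_F emb(F,G′).

Call the components of F over a cell its *parts*; they are vertices or tied edges. A homomorphism F → G′ is injective exactly when it is injective on parts. Möbius inversion gives

  emb(F,G′) = Σ_ρ (∏_{blocks B of ρ} μ(|B|)) · hom(F/ρ,G′),

where ρ partitions the parts over each cell. The coarsest ρ contributes w(F)·hom(Q,G′), because optional edges impose no constraint in a host.

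For any other ρ, choose a cell z over which F/ρ has at least two parts. Form a host A from F/ρ by collapsing every other cell to one part and adding all edges of optional colours. Each part over z has a colour that the other parts over z lack. Hence hom(F/ρ,A) = 1 and hom(Q,A) = 0.

The operator g(·) ↦ g(·) − g(·×A) multiplies each function hom(F′,·) by 1 − hom(F′,A). Applying all these operators to g therefore leaves exactly γ(Q)·hom(Q,·).

It remains to build a host G′ with hom(Q,G′) = cl_k(G). We use the standard grid encoding. Order V(G). Give the grid vertex (i,j) the following domain of pairs (x,y): those with x = y if i = j, and otherwise those with xy ∈ E(G) and (x < y ⇔ i < j). Require grid neighbours with equal i to agree on x, and those with equal j to agree on y. The solutions correspond bijectively to k-cliques.

Take a model of Γ in Q[S] whose branch sets are unions of cells. Use the domain of (i,j) as the fibre of each vertex in its branch set. Edges inside a branch set enforce equality, and edges between branch sets of grid neighbours enforce the grid constraint. All other fibres are singletons, and all other edges impose no constraint. ∎

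Call H **good** if 1 is an integer combination of the coefficients γ(Q) of tame blueprints. We must show that H is good when ms(H) is large.

## 3. Bounded treewidth and bouquets

If H has Γ as a minor, take Q = H with all vertices free. The only lift is H, so H is good. By the Excluded Grid Theorem [7], we may assume in Sections 3–5 that H has treewidth at most t = t(k), where t ≥ 1.

We use three standard facts about a graph with n vertices and treewidth at most t.

**(T1)** It has at most tn edges, at most 2^t·n + 1 cliques, and no K_{t+1,t+1} minor.

**(T2)** For every s ≥ 1, deleting at most (t+1)n/s vertices leaves components with at most s vertices.

**(T3)** For every vertex set Y, any family of disjoint connected sets outside Y has at most α(|Y|+1) distinct neighbourhoods in Y, where α = t + 2^t.

For (T2), repeatedly delete a lowest bag whose subtree holds more than s remaining vertices, and set that subtree aside. For (T3), start from the empty graph on Y. Whenever the neighbourhood of a set is not yet a clique, contract that set to add one missing edge. Then apply (T1) to the resulting minor on Y.

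Given a threshold d, write

  X = {v : deg_H(v) > d},  L = H − X.

The *label* of a vertex of L is its set of neighbours in X.

All our blueprints are quotients of H. In each case we show that the vertices of degree greater than d in a lift F can be identified with X. Then L_F := F − X is isomorphic to L. We write L_F = L if they are isomorphic over Q. Counting edges gives:

**(∗)** If L_F = L and no vertex has gained a neighbour in X, then F = H.

**Lemma 4 (short cycles).** Let L → R ← L′ be homomorphisms that are bijective on edges, and identify the three edge sets. Suppose L′ ≅ L, and every cycle of R of length at most K is a cycle of L. Then every cycle of L of length at most K is a cycle of L′.

*Proof.* Take a shortest counterexample Z. Since L′ ≅ L, some cycle Z′ of L′ of the same length is not a cycle of L. Its image in R is a closed trail, so it contains a cycle Z″ of R. Then Z″ is a cycle of L and a proper subset of Z′. So Z″ is not a cycle of L′, and it is a shorter counterexample. ∎

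We apply this to subgraphs P of L that have at most K vertices and map injectively to R. If two edges at a vertex of P lie on a common cycle of P, then they *stay together*: they share the corresponding end in L′. In particular, if P is connected, all its edges at a non-cut vertex stay together.

**Lemma 5 (bouquets).** For every c there is N_c > t with the following property. Call Y a *c-bouquet* if at least N_c connected sets C with |C| ≤ c satisfy N_H(C) = Y. If H has N_c distinct c-bouquets, then H is good.

*Proof.* The sets C are components of H − Y, so |Y| ≤ t by (T1). Put d = c + t. For N_c > d, all bouquets lie in X and all the sets C are components of L.

By the sunflower lemma and pigeonhole, we may pass to many bouquets with a common kernel and disjoint, nonempty, ordered petals. We may also assume that each has many copies of one graph C, all attached in the same way to the kernel and to the petal positions. Here "many" is as large as we like.

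Let 𝒩(H) be the set of neighbourhoods of components of L with at most c vertices. Each member has at most cd elements. By (T3), among p petals only O(p) pairs meet a common member of 𝒩(H). By Turán's theorem, we may assume that no member of 𝒩(H) meets two petals.

Assign a bouquet to each vertex a of Γ, and let z_a be the first vertex of its petal. Let v ∈ C be adjacent to this position. If |C| = 1, put u = v. Otherwise choose a non-cut vertex u ≠ v of C.

For each edge ab of Γ, take a fresh copy of C at a and a fresh copy at b, and identify their vertices u. Call the quotient Q. Its free vertices are the z_a and the vertices of these 2m copies. This is a blueprint.

Let F be a lift. Every fibre has at most m+1 vertices. We may assume that z_a has more than d(m+1) neighbours in Q, so some vertex over z_a has degree greater than d. Call that vertex z_a again. The other vertices of X still have degree greater than d, because many copies are unused. By counting, there are no further vertices of degree greater than d. So L_F ≅ L.

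Each edge of L gives its own colour, whose preimages lie in L_F. By counting, each has exactly one preimage and L_F has no other edges. In particular, any extra vertex over z_a is isolated in L_F.

Thus all unused components of L reappear in L_F with their old neighbourhoods. This has two consequences:

- The rest of L_F is isomorphic to 2m copies of C.
- 𝒩(F) ⊇ 𝒩(H), and equality holds because F ≅ H. So none of these 2m components is adjacent to two petals.

Suppose |C| = 1. Each merged fibre needs two vertices, one adjacent to z_a and one adjacent to z_b. These account for all 2m vertices, so L_F = L.

Suppose |C| ≥ 2. Then no extra vertex lies over z_a, and exactly two components lie over each glued pair. By Lemma 4, the edges at each original u stay together. If the merged fibre were a singleton, the component avoiding it would have fewer than |E(C)| edges. So the two components are the two original copies, and again L_F = L.

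Each original copy is adjacent to its own z_a, so it has no neighbour in another petal. By (∗), F = H. Hence Q is tame and γ(Q) = (−1)^m. ∎

## 4. Constructions from many copies of one piece

A **supply** consists of a threshold d, a connected graph P with some vertices marked as *ports*, and a family of disjoint induced copies of P in L. Every non-port vertex must have all its L-neighbours in its own copy, and must have the same label in all copies. Write |P| for the number of vertices of P.

A supply is *large* if the number of copies exceeds a sufficiently fast-growing function of k, d and |P|. Throughout this section, fix a large supply with |P| ≥ 2.

By (T1), the labels of non-port vertices use at most t vertices in total. Since L has maximum degree at most d, we may assume that the copies are at pairwise distance greater than |P| in L.

The blueprints in this section identify non-port vertices from different copies, and leave at least d+1 copies unused. Free vertices are images of non-port vertices of used copies, and include all merged vertices. Optional edges only join X to non-port vertices of used copies.

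**Lemma 6.** In every lift F of such a blueprint, X is the set of vertices of degree greater than d, so L_F ≅ L.

If moreover no edge is tied and no two edges of L are identified, then the blueprint is tame. In that case L_F arises from Q − X by splitting free vertices into non-isolated vertices, without duplicating any edge.

*Proof.* Each x ∈ X has more than d non-optional edges in Q. Indeed, either its edges are unaffected, or it is adjacent to every unused copy. The first claim follows by counting.

In the second situation, counting edges shows that each edge of Q − X has exactly one preimage. The isolated vertices of L are fixed and remain isolated, so L_F has no others. Thus each vertex over a free vertex has a private edge. ∎

### Probes

The main difficulty is that a merged vertex may stay merged in a lift while another vertex splits in its place. The next device cancels these lifts.

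Take a blueprint Q_∅ as in the second part of Lemma 6. Let E be a set of merged vertices, where each e ∈ E is formed from two copies of the same vertex u_e of P. For each e take a fresh copy P_e, and call its vertex u_e the *probe* of e. Make the edges from X to E and to the probes optional.

For A ⊆ E, obtain Q_A by identifying each e ∈ A with its probe. All other vertices of the copies P_e remain fixed. We say that *probes stay alone* if, for every A, every lift of Q_A and every e ∈ A, some vertex over e has exactly the L-edges of the probe.

**Lemma 7.** If probes stay alone, then

  Σ_{A⊆E} γ(Q_A) = Σ_{lifts F of Q_∅} w(F) · ∏_{e∈E} (1 − j_e(F)).

*Proof.* Composition with Q_∅ → Q_A is a bijection on lifts. Its inverse sends each probe, recognized by its L-edges, back to its fixed vertex. This gives a lift because e and its probe have the same label and their edges to X are optional.

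The bijection raises j_e by one for each e ∈ A. Now use μ(j+1) = −j·μ(j). ∎

### Pieces with three tips

A *tip* is a non-port vertex that is not a cut vertex of P.

Take a graph of maximum degree 3 that has Γ as a minor. Subdivide every edge to obtain a bipartite graph W of girth greater than |P|. Properly colour its edges with 1, 2, 3. If connected sets S_a, for a ∈ V(W), intersect exactly when their indices are adjacent, then their union has Γ as a minor.

Suppose a connected port-free set S_0 ⊆ V(P) contains distinct tips u_1, u_2, u_3. Take a copy P_a for each a ∈ V(W). For each edge ab of colour i, identify u_i in P_a with u_i in P_b. Let the images of these copies of S_0 be free, and give every merged vertex a probe.

Lemma 4 applies to Q_A − X with K = |P|. To see this, consider a cycle of length at most |P| that is not a cycle of L. It breaks into paths of L joined by identifications. Since the copies are far apart, each path joins two distinct merged tips of one copy, which must be some P_a. This gives a closed trail in W of length at most |P|, a contradiction.

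So the edges at every tip stay together. In particular, each P_e is a subgraph of every L_F.

**Lemma 8.** If probes stay alone in this construction, then H is good.

*Proof.* In Lemma 7, only lifts with all j_e ≥ 2 contribute. Counting vertices, all j_e then equal 2 and all other fibres are singletons. Since the edges at each tip stay together, L_F = L. By (∗), F = H. So the sum is 1. ∎

We now give three conditions under which probes stay alone. Let B(v,r) be the ball of radius r around v, and let φ_r(v) be the number of edges with an end in this ball.

A *twig* of a graph is a nonempty connected vertex set with at most one neighbour outside it. A vertex is *n-deep* if it lies in no twig with at most n vertices. A vertex that is n-deep in a subgraph is n-deep in the whole graph, because a twig restricts to a union of twigs.

**Lemma 9.** H is good in each of the following cases.

(a) For some o ∈ V(P) and some r, the ball B(o,3r) is port-free, B(o,r) contains three tips, and φ_r(v) ≤ φ_r(o) for all v ∈ B(o,2r).

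(b) P has a port-free twig Z that contains three tips and has a neighbour that is |Z|-deep in P − Z.

(c) For some s ≥ 1, a block B of P contains a connected set R of at least 2s+1 non-port vertices with the following property. For each v ∈ R, every component of P − v that misses B is port-free and has fewer than s vertices.

*Proof.* We verify the hypothesis of Lemma 8.

**(a)** Take S_0 = B(o,r). Every vertex of L with φ_r > φ_r(o) is at distance more than 2r from each copy of o. Its r-ball therefore consists of fixed vertices, and its value does not drop in L_F. If a probe were not alone, the vertex o of its copy would also have φ_r > φ_r(o) in L_F. Then L_F would have more such vertices than L, which is impossible.

**A common argument for (b) and (c).** Let n ≥ 1. Suppose U is a union of port-free twigs of P, each with at most n vertices. Call their neighbours *roots*, and suppose the roots are n-deep vertices of P − U. Suppose each u_i lies in one of these twigs that has exactly n vertices. Let L° be L minus the copies of U in all P_a and P_e. Finally, suppose that the L°-edges at every vertex stay together, so that L° is a subgraph of every L_F.

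Every n-deep vertex of L lies in L° and is n-deep there. Indeed, a twig of L° with at most n vertices contains no root, so it is also a twig of L. Thus all n-deep vertices of L remain n-deep in L_F.

Suppose a probe is not alone. Let Z be its twig, b the root of Z, and z ∈ Z a neighbour of b. A twig of L_F that contains z and has at most n vertices must avoid b, so its neighbour is b. It then contains all of Z and also the far end of the extra edge at the probe. That is more than n vertices. So z is an additional n-deep vertex, contradicting L_F ≅ L.

**(b)** Apply this argument with S_0 = U = Z and n = |Z|. All vertices of L° are fixed.

**(c)** Call the components of P − v that miss B the *twigs at v*. Let n(v) be their maximum size, or 0 if there are none. Choose distinct b_1, b_2, b_3 ∈ R with a common value n.

If n = 0, take u_i = b_i and S_0 = R. If n ≥ 1, choose a twig Z_i of size n at b_i and a tip u_i ∈ Z_i, for example a vertex farthest from b_i. Then take S_0 = R ∪ Z_1 ∪ Z_2 ∪ Z_3.

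No vertex v ∈ R∖{b_1,b_2,b_3} splits in a lift. Its edges in B stay together, and so do its edges to any one twig. A second vertex over v would therefore create a component with fewer than |P| vertices. All components of L of that size already reappear in L_F, so this is impossible.

If n = 0, counting vertices now shows that all merged tips, including the probes, are separated.

If n ≥ 1, let U be the union of all twigs at b_1, b_2, b_3. A twig that meets B contains all but at most one vertex of B, and |B| > n+1. So each b_i is n-deep in P − U. Its L°-edges all lie in B and stay together. The common argument applies. ∎

### Paths

**Lemma 10.** If P has no ports and |P| ≥ 3, then H is good.

*Proof.* A connected graph that is not a path has at least three non-cut vertices. In that case Lemma 9(a) applies with r = |P|. So let P = v_0…v_ℓ with ℓ ≥ 2, and suppose H is not good.

Group the components of L isomorphic to P into *classes*, according to their label sequence up to reversal. Let c = |P|. A class of size at least N_c gives a c-bouquet, so by Lemma 5 there are at most N_c·2^{tc} such classes. One class is very large. Hence there is a large class, of size n_0 say, such that no class has size in [n_0 − 3m, n_0). Use this class as the supply. Write its labels as λ_0,…,λ_ℓ, oriented so that |λ_0| ≥ |λ_ℓ|.

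Take 2m copies, one for each half-edge of Γ. List them so that the half-edges at each vertex are consecutive. Make two kinds of identification:

- Identify v_{ℓ−1} of each copy with v_0 of the next. Call these vertices *joints*.
- For each edge of Γ, identify the vertices v_ℓ of its two copies, and give this vertex a probe.

Let all vertices of the 2m copies be free. They induce a graph with Γ as a minor.

In every lift, the components of L_F over the used copies are paths of length ℓ. Each P_e therefore forms a whole component, so probes stay alone. By Lemma 7, we need only consider lifts of Q_∅ that split every probed vertex.

Each joint has degree 3 in Q − X, so it splits too. Counting vertices, each merged vertex splits in two and no other vertex splits. Thus at each joint exactly one edge is separated from the other two.

This edge is not v_{ℓ−1}v_ℓ, which would then be a whole component. By induction along the list, it is not v_{ℓ−2}v_{ℓ−1}, which would then end a component of length ℓ−1. So it is the first edge of the next copy, and L_F = L.

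Only the 3m used components can have changed labels. No class of size below n_0 can grow to size n_0. The number of classes of size at least n_0 is an isomorphism invariant, so all used components remain in our class.

Suppose one of them now has the reversed label sequence. The label of v_ℓ cannot grow, so λ_0 ⊆ λ_ℓ, and hence λ_0 = λ_ℓ. The labels of v_1,…,v_{ℓ−2} cannot change, so λ_i = λ_{ℓ−i} for 1 ≤ i ≤ ℓ−2. The sequence is therefore a palindrome, and nothing has changed.

Thus F = H, and the sum in Lemma 7 is ±1. So H is good. ∎

Put ℓ_0 = 18·4^t. A *bare path* is a path v_1…v_{ℓ_0} of non-port vertices that all have degree 2 in P. The next lemma is the only place where tied edges are used.

**Lemma 11.** If |P| > 2ℓ_0 and P has a bare path, then H is good.

*Proof.* By pigeonhole there are indices 2 ≤ i_1 < … < i_6 ≤ ℓ_0 − 2, at least 3 apart, for which the pairs (v_i, v_{i+1}) have the same labels.

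Take a copy P_a for each a ∈ V(W). For an edge ab of colour h, put i = i_{2h−1} and j = i_{2h}. This edge has two *junctions*:

- identify (v_i, v_{i+1}) in P_a with (v_j, v_{j+1}) in P_b;
- identify (v_j, v_{j+1}) in P_a with (v_i, v_{i+1}) in P_b.

Let J be a set of junctions that contains at least one for every edge of W. Form Q_J by making these identifications and tying the merged edges. Let the images of the bare paths be free. This is a blueprint.

Let F be a lift. The vertices of degree at least 3 in L are fixed and keep degree at least 3 in L_F. So all vertices over free vertices have degree at most 2 in L_F. Each merged vertex has degree 3 in Q_J − X and must split. Counting vertices, merged fibres have size 2 and all others have size 1.

Every non-tied edge of Q_J − X at a merged vertex leads to an unmerged free vertex of degree 2. Hence every non-tied edge of Q_J − X has exactly one preimage. Counting edges, every tied edge has two. Each vertex in a merged fibre thus has one tied edge and one private edge in L_F, so Q_J is tame. No label can grow, so counting edges again shows that all labels are unchanged.

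It follows that F is one of the graphs H_I with I ⊆ J. Here H_I is obtained from H by exchanging the two continuations of the paths at each junction in I. Let χ(I) = 1 if H_I ≅ H, and χ(I) = 0 otherwise. Distinct sets I with χ(I) = 1 give distinct lifts, so

  γ(Q_J) = (−1)^{|J|} Σ_{I⊆J} χ(I).

Exchanging at both junctions of one edge creates a new component of H_I − X. It is a cycle of length 2(j−i) < |P|. All degrees are unchanged and all old components with fewer than |P| vertices persist, so χ(I) = 0 in this case.

Now sum over J. For fixed I, an edge e of W contributes the factor Σ(−1)^{|J_e|}, taken over nonempty sets J_e ⊇ I_e of its two junctions. This factor is −1 if I_e is empty and 0 if |I_e| = 1. Only I = ∅ survives, and Σ_J γ(Q_J) = ±1. ∎

## 5. One of the constructions always applies

**Lemma 12.** There is C_0, depending only on k, with the following property. If H is not good, then every large supply with p ports satisfies |P| ≤ C_0(p+1).

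*Proof.* We may assume |P| > 2ℓ_0. By Lemma 11, P has no bare path.

Let T be the tree whose nodes are all vertices and all blocks of P, with adjacency given by membership. Its leaves are the non-cut vertices. A *branch* at a node ν is a component of T − ν. The *size* of a subtree is its number of vertices of P. A branch is *s-light* if it is port-free and has size at most s.

Since there is no bare path, T has no path of 2ℓ_0+2 non-port nodes of degree 2. So for some constant c, every port-free branch of size greater than c contains three tips. All bounds below depend only on k and s, and not on d.

*Step 1. There is g(s) such that a node ν with h branches that are not s-light has degree at most g(s)(h+1).*

If ν is a vertex, put Y = {ν} and consider the vertex sets of its light branches.

If ν is a block B, let Y consist of the h vertices of B whose branches are not light. By Lemma 9(c), each component of B − Y has at most 2s vertices. Consider these components, each together with the branches of its vertices.

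In both cases we have disjoint connected port-free sets with at most 2s² vertices each. Their neighbours in H lie in Y or among the at most t label vertices.

If N_{2s²} of these sets had the same neighbourhood, each copy of P would give a different bouquet, and Lemma 5 would apply. So by (T3) there are at most α·N_{2s²}·(|Y|+t+1) sets. This proves Step 1.

*Step 2. There is g′(s) with the following property. Let Π be a port-free path in T. Suppose all components of T − Π are s-light, except at most two that are attached at ends of Π. Then Π and the light components have total size at most g′(s).*

By Step 1, the nodes of Π have bounded degree, so it suffices to bound the length of Π.

Away from the ends of Π, blocks have bounded size and vertices have bounded degree in P. Every 2ℓ_0+2 consecutive inner nodes of Π have a light branch attached, and that branch contains a tip. So there are bounded r and Φ such that every vertex on Π or in a light component, far from the ends, has three tips within distance r and satisfies φ_r ≤ Φ.

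If Π is long enough, these properties hold throughout a port-free ball of radius 2rΦ+3r around a middle vertex. Start at that vertex, and repeatedly move to a vertex within distance 2r that has larger φ_r. After at most Φ moves we reach a vertex satisfying Lemma 9(a), a contradiction.

*Step 3. There is s_1 with the following property. If A_0, A_1, A_2 are distinct branches at a node ν, and A_0 is port-free and no larger than either of the others, then A_0 is s_1-light.*

We first find a twig Z. If ν is a vertex, put b = ν and let Z be the vertex set of A_0. If ν is a block, let b be its vertex in A_0, and let Z be the vertex set of a largest branch at b inside A_0. If A_0 has size greater than s_1 := 1 + 2c·g(c), then |Z| > c in both cases; the second case uses Step 1. So Z contains three tips.

Consider a twig of P − Z that contains b. Its neighbour, if any, lies outside one of A_1 and A_2, say A_1. The twig then contains all vertices of A_1. If ν is a block, this uses that it has at least three vertices and is therefore 2-connected. So the twig has more than |Z| vertices. Hence b is |Z|-deep in P − Z, contradicting Lemma 9(b).

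*Step 4. Every port-free branch of size at most |P|/2 is s_2-light, where s_2 = g′(s_1).*

Descend from the top of the branch to a leaf, always entering a largest child subtree. Each side branch is no larger than the branch we enter, and no larger than the branch above. By Step 3 it is s_1-light. Now apply Step 2.

*Conclusion.* Choose a centroid of T, that is, a node whose branches all have size at most |P|/2. Let T_0 be the smallest subtree containing the centroid and the ports. By Step 4, every component of T − T_0 is s_2-light.

Mark the centroid, the ports, and the nodes of degree at least 3 in T_0. There are at most 2p+2 marked nodes, and their degrees in T_0 sum to at most 4p+4. The rest of T_0 consists of at most 2p+1 paths. Apply Step 1 to the marked nodes and Step 2 to these paths. This gives |P| = O(p+1). ∎

**Lemma 13.** Let 0 < ε ≤ 1/3. Suppose H is not good and ms(H) is sufficiently large in terms of k and ε. Then H has a large supply with |P| ≥ 3 and at most ε|P| ports.

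*Proof.* Let Y be the union of all 2-bouquets. By Lemma 5, |Y| ≤ tN_2. Let H° be the union of the components of H − Y that have at least three vertices, and let n = |V(H°)|. Then n ≥ ms(H) − |Y|, so we may take n as large as needed.

All degrees below are degrees in H. Their sum over H° is at most σn, where σ = 2t + tN_2.

Put η = ε/10. Choose a rapidly increasing sequence of integers d_0 < d_1 < …, with d_0 ≥ σ/η, depending only on k and ε. Among its first ⌈σ/η⌉ intervals there is one, say (d,d′], such that the vertices of H° with degree in (d,d′] have total degree at most ηn.

Delete from H° the at most ηn vertices of degree greater than d. By (T2), delete a set Z of at most ηn/d further vertices, so that the remaining components have at most s = ⌈(t+1)d/η⌉ vertices. Call these components *pieces*.

Call a vertex of a piece a port if it has a neighbour outside its piece of degree at most d′. Such a neighbour lies in Z, or lies in Y, or is a vertex of H° with degree in (d,d′]. For large n, there are therefore at most 2ηn + |Y|d′ ≤ 3ηn ports.

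The pieces cover at least (1−2η)n vertices. Those in which more than an ε-fraction of the vertices are ports cover at most 0.3n vertices. So at least n/(2s) pieces have at most an ε-fraction of ports.

At most |Y| + σn/d′ vertices of degree greater than d′ are adjacent to pieces. By (T3), for large n, at least d′/(4sασ) of our pieces have the same set of neighbours of degree greater than d′. This set has at most sd elements.

The number of possibilities for a piece, its ports and its edges to this set is bounded in terms of s and d. If d′ is large enough in terms of d, k and ε, pigeonhole gives a large supply with threshold d.

Suppose |P| ≤ 2. Then P has no ports, so the common neighbourhood of its copies is a 2-bouquet and lies in Y. The copies are then components of H − Y with at most two vertices, contrary to the definition of H°. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2(a).** Suppose H is not good and ms(H) is large. Then H has treewidth at most t. Apply Lemma 13 with ε = min(1/3, 1/(3C_0)), and let p be the number of ports.

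If p ≥ 1, then Lemma 12 gives |P| ≤ 2C_0·p ≤ 2|P|/3, which is absurd. So p = 0, and H is good by Lemma 10. This contradiction shows that H is good whenever ms(H) exceeds some M_0 = M_0(k).

A blueprint that has a lift has at most |V(H)| vertices. So the relevant tame blueprints, their coefficients and the required integer combination can be found by finite search. Now apply Lemma 3. ∎

**Proof of Theorem 2(b).** By (a), we may assume ms(H) ≤ M_0. Delete at most M_0 vertices to leave maximum degree at most 1. If vc(H) is large, many disjoint edges remain. By pigeonhole, they contain a large supply with P = K_2, no ports, and d = M_0 + 1.

Take one copy of P for each edge of the bipartite graph W. Glue the copies to form W, putting the first vertex of P on one side and the second on the other. Let these vertices be free.

Lemma 6 applies, since it does not use the treewidth bound. The part of L_F over W must be a matching, so L_F = L. By (∗), H is the only lift. Hence

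  γ(Q) = ∏_{a∈V(W)} μ(deg_W a) = ±2^e

for some e, since all degrees in W are at most 3. Apply Lemma 3. ∎

**Proof of Theorem 1.** The polynomial-time cases are proved in [1,2].

For hardness, let (G,k) be given. In case 3, enumerate 𝓗 until a good graph H appears. In case 2, enumerate until some H has a tame blueprint with coefficient ±2^e, or is good. Both tests are decidable, and the proof of Theorem 2 shows that the search ends. The time it takes depends only on k.

The identity of Theorem 2 then yields cl_k(G) mod q in case 3. In case 2 it yields 2^e·cl_k(G) mod q, and hence cl_k(G) mod q′.

For the converse reduction, order V(G) and let h = |V(H)|. For each graph H′ ≅ H on {1,…,h}, count the increasing tuples (x_1,…,x_h) with x_i x_j ∈ E(G) for all ij ∈ E(H′). This is the number of h-cliques in an h-partite graph with h·|V(G)| vertices. The sum over H′ is sub(H,G).

So #Sub(𝓗) reduces to counting cliques, modulo any integer. In case 2, use this reduction modulo q′ and the algorithm of [2] modulo 2^a, and combine the answers by the Chinese remainder theorem. ∎
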